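\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{standing}{Standing Assumptions}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}

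\title{Fourier's Law for Anharmonic Chains\\ with Conservative Noise and Singular Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Fourier's law in linear response for unpinned anharmonic chains with momenta in $\R^d$, $d\ge3$, perturbed by a nearest-neighbour noise that conserves energy and acts only on the momenta. For a chain of $N$ particles between two Langevin reservoirs, $N$ times the thermal conductance converges to a finite positive limit. This limit is independent of the coupling to the reservoirs and equals the Green--Kubo conductivity. The temperature profile becomes linear. The anharmonicity and the strength of the noise are arbitrary, and the interaction may be singular.

At fixed length, we use hypocoercivity for singular potentials to solve the response equation for a complex family of boundary couplings. In an unphysical part of this family the thermal resistance is superadditive in the length. Analytic continuation carries the resulting convergence to the physical coupling.
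\end{abstract}

\noindent\textbf{MSC Classification (2020)}: 82C70, 82C31, 60H10, 47D07

\section{Introduction and Main Results}

We investigate heat conduction through a chain of $N\ge2$ particles with momenta $p_1,\dots,p_N\in\R^d$, joined by springs with elongations $r_1,\dots,r_{N-1}\in\R^k$, where $1\le k\le d$. The dynamics is given by the stochastic differential equation
\begin{equation}\label{eq:sde}
\begin{split}
\dd r_i&=Q(p_{i+1}-p_i)\,\dd t,\\
\dd p_i&=(\tau_i-\tau_{i-1})\,\dd t+\sqrt{2\gamma}\,\bigl((\circ\,\dd W_i)\,p_{i+1}-(\circ\,\dd W_{i-1})^{\top}p_{i-1}\bigr)\\
&\qquad+\mathbf 1_{\{1,N\}}(i)\bigl(-\alpha p_i\,\dd t+\sqrt{2\alpha T_i}\,\dd B_i\bigr).
\end{split}
\end{equation}
Here $Q$ is the projection onto the first $k$ coordinates, and $\tau_i=Q^\top\nabla V(r_i)$ is the tension of the $i$-th spring. The potential $V$ is defined on an open set $\Omega\subset\R^k$ and blows up at its boundary. The $W_i$ and $B_i$ are independent standard Brownian motions in $\R^{d\times d}$ and $\R^d$. Terms containing $\tau_0,\tau_N,W_0$ or $W_N$ are omitted, and $\gamma,\alpha>0$. The noise driven by $W_i$ exchanges kinetic energy across the \emph{bond} $i$, that is, between the particles $i$ and $i+1$. Like the Hamiltonian motion, it conserves
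\[
H=\sum_{i=1}^N\tfrac12|p_i|^2+\sum_{i=1}^{N-1}V(r_i).
\]
The two reservoirs have temperatures $T_1=1+\delta$ and $T_N=1$.

Let $\cJ_N(\delta)$ be the energy current in the steady state. Fourier's law predicts that the thermal conductivity
\begin{equation}\label{eq:problem}
\kappa=\lim_{N\to\infty}\ \lim_{\delta\to0}\ \frac{N\cJ_N(\delta)}{\delta}
\end{equation}
exists in $(0,\infty)$, that it is a property of the bulk, and that the temperature profile is linear. Moreover, $\kappa$ should be given by the Green--Kubo formula, which refers only to the isolated system in equilibrium. Deriving these statements for anharmonic oscillators is a basic problem of non-equilibrium statistical mechanics, see \cite{BLR}. They are false for the deterministic harmonic chain \cite{RLL}. Conservative noise was introduced to supply the mixing that one cannot prove for Hamiltonian dynamics.

Even with noise, the proofs of \eqref{eq:problem} for oscillator chains that we know of require harmonic forces, for which the equations for the second moments close. This is the case for the self-consistent reservoirs of \cite{BLL} and for the work of Bernardin and Olla \cite{BO05}, whose noise is the scalar version of the one in \eqref{eq:sde}.

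There are several partial results for anharmonic forces. Bounds on the Green--Kubo integral are given in \cite{BBO}. For random velocity flips, its existence and further bounds are obtained in \cite{BO11}. For self-consistent reservoirs, the finite-size conductivity is shown in \cite{BLLO} to remain bounded. Liverani and Olla \cite{LO} derive an autonomous energy dynamics in a weak coupling limit. Olla and Sasada \cite{OS} prove diffusive equilibrium fluctuations of the energy, with a noise that moves the positions as well. To our knowledge, neither the existence of the limit \eqref{eq:problem} nor its agreement with the Green--Kubo formula has been established for an anharmonic chain with conservative noise on the momenta. We prove both for \eqref{eq:sde} when $d\ge3$.

To describe the approach, write $\nabla_i=\nabla_{p_i}$ and introduce the vector fields
\[
A=\sum_{i=1}^{N-1}\Bigl(Q(p_{i+1}-p_i)\cdot\nabla_{r_i}+\tau_i\cdot(\nabla_i-\nabla_{i+1})\Bigr),\qquad
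Y_i^{lm}=p_{i+1}^m\partial_{p_i^l}-p_i^l\partial_{p_{i+1}^m}.
\]
They annihilate $H$ and are antisymmetric with respect to the Gibbs measure $\mu_N\propto e^{-H}$ on $E_N=\Omega^{N-1}\times\R^{dN}$. Let $Y_iF$ be the matrix $(Y_i^{lm}F)_{l,m\le d}$, and let stars denote formal adjoints in $L^2(\mu_N)$. The generator of \eqref{eq:sde} is
\begin{equation}\label{eq:gen}
L_\delta=A-\gamma\sum_iY_i^*Y_i-\alpha(\nabla_1^*\nabla_1+\nabla_N^*\nabla_N)+\alpha\delta\Delta_{p_1}.
\end{equation}
The symmetric part of $L_0$ vanishes on all functions of $r$, so inverting $L_0$ is a hypocoercive problem. We solve it with the idea that Chen, Grothaus and Pfohl \cite{CGP} use for Hamiltonian diffusions with singular drift, building on \cite{DMS} and \cite{CHSG}. If $|\nabla^2V|$ is small compared with $|\nabla V|^2$, then the singular term in Bochner's identity can be absorbed, and the transport operator recovers the missing coercivity. We need this in a form which also covers operators that are not Markov generators. Namely, we replace $\alpha$ by a complex number $a$ on functions that are even in $p$, and by a complex number $b$ on functions that are odd in $p$. This yields a conductance $G_N(a,b)$ that is holomorphic and has nonnegative real part for $\Re a,\Re b>0$.

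The constants in this step depend on $N$. The limit $N\to\infty$ rests on two further observations. First, conditioning a steady current on a block of particles produces a current in a shorter chain. If $a$ is large and $b$ is small, the boundary terms so created cost less than the dissipation lost in the conditioning. The resistance is then superadditive, and $NG_N(a,b)$ converges. Second, Vitali's theorem extends this convergence to $a=b=\alpha$.

Several ingredients have precedents. Proposition~\ref{prop:hypo} is a kinetic Poincar\'e inequality in the spirit of \cite{AAMN}. Variational principles for non-reversible processes, of the kind used in Section~\ref{sec:thomson}, are developed in \cite{GL,LMS}. Subadditive quantities are a standard tool in homogenization, see \cite{DM} and, for reversible particle systems, \cite{GGM}. Analyticity of effective conductivities in material parameters is exploited in \cite{GP}. The splitting of the boundary coupling by parity, and its use to remove the boundary layer, appear to be new.

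The following hypotheses are those imposed on the position potential in \cite{CGP}, with smoothness in place of $C^2$ regularity.

\medskip\noindent\textbf{Assumptions on the potential.}
\begin{itemize}
\item[(V1)] The set $\Omega$ is open, connected and nonempty. The function $V\in C^\infty(\Omega)$ is nonnegative and has compact sublevel sets. The measure $e^{-V}\dd r$ is finite, and $\nu$ denotes its normalization.
\item[(V2)] There is $C<\infty$ with $\operatorname{Var}_\nu(g)\le C\int|\nabla g|^2\dd\nu$ for all $g\in C_c^\infty(\Omega)$.
\item[(V3)] $\sigma^2:=\int|\nabla V|^2\dd\nu<\infty$.
\item[(V4)] For each $\varepsilon>0$ there is $C_\varepsilon<\infty$ with $|\nabla^2V|\le\varepsilon|\nabla V|^2+C_\varepsilon$ on $\Omega$.
\end{itemize}

\begin{theorem}[Steady state]\label{thm:ness}
Assume \textup{(V1)--(V4)}. For each $N\ge2$ there is $\delta_N\in(0,1)$ such that, for $|\delta|<\delta_N$, equation \eqref{eq:sde} has exactly one invariant probability measure $\mu_{N,\delta}$. Its density with respect to $\mu_N$ is an analytic function of $\delta$ with values in $L^2(\mu_N)$.
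\end{theorem}

In particular, the current into the right reservoir and the kinetic temperatures,
\[
\cJ_N(\delta)=\alpha\int(|p_N|^2-d)\,\dd\mu_{N,\delta},\qquad T_{N,i}(\delta)=\frac1d\int|p_i|^2\,\dd\mu_{N,\delta},
\]
are differentiable at $\delta=0$.

\begin{theorem}[Fourier's law]\label{thm:fourier}
Assume \textup{(V1)--(V4)}, and let $d\ge3$ and $\gamma>0$. There is $\kappa\in(0,\infty)$ such that, for every $\alpha>0$,
\[
\lim_{N\to\infty}N\cJ_N'(0)=\kappa\qquad\text{and}\qquad\lim_{N\to\infty}\ \max_{1\le i\le N}\Bigl|T_{N,i}'(0)-\Bigl(1-\frac iN\Bigr)\Bigr|=0.
\]
\end{theorem}

For the Green--Kubo formula we consider the \emph{ring}. This is \eqref{eq:sde} with $N$ particles and $N$ springs, indices modulo $N$, and no reservoirs. It is started from its product Gibbs measure at temperature one. Set
\[
j_i=-\tau_i\cdot p_{i+1},\qquad J=\sum_{i=1}^Nj_i,\qquad
\kappa_N(\lambda)=\gamma d^2+\frac1N\int_0^\infty e^{-\lambda t}\,\mathbb E[J(0)J(t)]\,\dd t.
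\]
The constant $\gamma d^2$ is the direct contribution of the noise, compare \cite{BBO}.

\begin{theorem}[Green--Kubo formula]\label{thm:gk}
In the setting of Theorem~\ref{thm:fourier},
\[
\lim_{\lambda\downarrow0}\ \limsup_{N\to\infty}\ |\kappa_N(\lambda)-\kappa|=0,\qquad\text{and}\qquad\gamma d^2\le\kappa\le\gamma d^2+\frac{\sigma^2}{2d\gamma}.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[i)] Any reference temperature $T$ is covered, provided $V/T$ satisfies the assumptions. Rescaling momenta and time gives $\kappa(T;V,\gamma)=\sqrt T\,\kappa(1;V/T,\gamma/\sqrt T)$.
\item[ii)] The condition $d\ge3$ enters only through a Hardy inequality in Lemma~\ref{lem:trace}. It concerns the momenta, and scalar springs ($k=1$) are allowed. Our proof does not cover $d=1,2$, and so it does not cover the scalar noise of \cite{BO05}.
\item[iii)] The limits are taken in the order \eqref{eq:problem}. We make no claim about a fixed temperature difference as $N\to\infty$, about pinned chains, or about $\gamma=0$.
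\end{enumerate}
\end{remark}

\begin{example}
Up to additive constants, the following potentials are admissible.
\begin{enumerate}
\item[i)] For $k=1$: nonconstant polynomials of even degree with positive leading coefficient (Fermi--Pasta--Ulam--Tsingou chains), the Toda potential $e^{-r}+r$, and the Lennard-Jones potential $r^{-12}-r^{-6}+Pr$ on $(0,\infty)$ at pressure $P>0$. These are bounded perturbations of convex functions, which gives (V2).
\item[ii)] For $k=d=3$, that is, for a chain moving in space: $(|r|^2-1)^2$ on $\R^3$ and $|r|^{-12}+|r|^2$ on $\R^3\setminus\{0\}$. Here $|\nabla V|\to\infty$ as $V\to\infty$, so (V2) follows from \eqref{eq:weight} and Rellich's theorem.
\end{enumerate}
\end{example}

Section~\ref{sec:hypo} contains the hypocoercive estimates and the construction of the steady state. In Section~\ref{sec:thomson} we define $G_N(a,b)$ and derive its variational principle. Section~\ref{sec:blocks} treats the conditioning on blocks. Theorems~\ref{thm:fourier} and~\ref{thm:gk} are proved in Sections~\ref{sec:fourier} and~\ref{sec:gk}. Approximation arguments are collected in Appendix~\ref{app}.

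\section{Hypocoercivity at Fixed Length}\label{sec:hypo}

\begin{standing}
Assumptions (V1)--(V4) hold from now on. In this section $N$ is fixed, constants may depend on $N$, and functions may be complex-valued. We write $\|\cdot\|$ for the norm of $L^2(\mu_N)$ and $\ip\cdot\cdot$ for the bilinear pairing, also for vector and matrix fields.
\end{standing}

\subsection{The Function Spaces}

Let $\cD=C_c^\infty(E_N)$ and
\[
|F|_1^2=\sum_i\|Y_iF\|^2+\|\nabla_1F\|^2+\|\nabla_NF\|^2,
\]
with derivatives in the sense of distributions. Let $\cV$ be the Hilbert space of all $F$ with $\|F\|_{\cV}^2=\|F\|^2+|F|_1^2<\infty$, and let $\|\cdot\|_*$ be the norm of its dual $\cV^*$. Let $\cW$ consist of those $F\in\cV$ for which the distribution $AF\colon g\mapsto-\ip F{Ag}$ is continuous in the norm of $\cV$. We give it the norm $\|F\|_{\cV}+\|AF\|_*$. On the ring we use the same definitions, without the terms $\nabla_1F$ and $\nabla_NF$. The next lemma is proved in the appendix.

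\begin{lemma}\label{lem:dense}
\begin{enumerate}
\item[i)] $V\in L^2(\nu)$ and $\int\nabla V\dd\nu=0$.
\item[ii)] Both for the chain and for the ring, $\cD$ is dense in $\cV$ and in $\cW$. Hence
\begin{equation}\label{eq:anti}
\ip{AF}{F'}+\ip{AF'}F=0\qquad\text{for all }F,F'\in\cW.
\end{equation}
\end{enumerate}
\end{lemma}

The total energy $H$ and the partial energies $H_x=\sum_{i\le x}(\frac12|p_i|^2+V(r_i))$, $1\le x<N$, belong to $\cW$. They satisfy
\begin{equation}\label{eq:Hx}
AH_x=-j_x,\qquad Y_iH_x=\delta_{ix}\,p_x\otimes p_{x+1},\qquad\nabla_1H_x=p_1,\qquad\nabla_NH_x=0.
\end{equation}
We also record that
\begin{equation}\label{eq:adj}
Y_i^*(p_i\otimes p_{i+1})=d\,(|p_i|^2-|p_{i+1}|^2),\qquad\nabla_i^*p_i=|p_i|^2-d.
\end{equation}
The flow of $Y_i^{lm}$ is a plane rotation that preserves $\mu_N$. Therefore
\begin{equation}\label{eq:rot}
\|F\circ\exp(tY_i^{lm})-F\|\le|t|\,\|Y_i^{lm}F\|.
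\end{equation}

\subsection{The Hypocoercive Estimate}

Let $U(r)=\sum_iV(r_i)$ and $\Delta_U=\Delta_r-\nabla U\cdot\nabla_r$. The potential $U$ on $\Omega^{N-1}$ inherits (V1)--(V4). The following estimate is the one of \cite{CHSG,CGP}, and we include its short proof.

\begin{lemma}\label{lem:ell}
For $w\in C_c^\infty(\Omega^{N-1})$ we have $\|\nabla w\|+\|\nabla^2w\|\le C\|\Delta_Uw\|$. The functions $\Delta_Uw$ are dense among the centred square-integrable functions of $r$.
\end{lemma}

\begin{proof}
For compactly supported Lipschitz $g$, integration by parts gives
\[
\|g\nabla U\|^2=\int\bigl(\nabla|g|^2\cdot\nabla U+|g|^2\Delta U\bigr)\dd\mu_N.
\]
With Young's inequality and (V4) this yields
\begin{equation}\label{eq:weight}
\|g\nabla U\|^2\le C(\|\nabla g\|^2+\|g\|^2).
\end{equation}
By Bochner's identity and (V4),
\[
\|\nabla^2w\|^2\le\|\Delta_Uw\|^2+\varepsilon\bigl\||\nabla U|\,|\nabla w|\bigr\|^2+C_\varepsilon\|\nabla w\|^2.
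\]
For small $\varepsilon$, the middle term is absorbed by applying \eqref{eq:weight} to the components of $\nabla w$. The Poincar\'e inequality gives $\|\nabla w\|\le C\|\Delta_Uw\|$. The density statement is proved in the appendix.
\end{proof}

\begin{proposition}\label{prop:hypo}
Every centred $F\in\cW$ satisfies $\|F\|\le C(|F|_1+\|AF\|_*)$.
\end{proposition}

\begin{proof}
Let $\Pi_i$ be the average over $p_i$, and let $\Pi=\Pi_1\cdots\Pi_N$. The Gaussian Poincar\'e inequality gives $\|F-\Pi_1F\|\le\|\nabla_1F\|$. The map $O\colon(p_i,p_{i+1})\mapsto(p_{i+1},-p_i)$ is a product of $d$ quarter turns, and $\Pi_{i+1}(F\circ O)=(\Pi_iF)\circ O$. So \eqref{eq:rot} gives
\[
\|F-\Pi_{i+1}F\|\le\|F-\Pi_iF\|+C\|Y_iF\|.
\]
By induction, $\|F-\Pi F\|\le\sum_i\|F-\Pi_iF\|\le C|F|_1$.

To estimate $\Pi F$, let $\pi_i=-Q(p_1+\dots+p_i)$. Then $A\pi_i=-\nabla V(r_i)$, and the mean of $\pi_i\otimes Q(p_{j+1}-p_j)$ is $\delta_{ij}$ times the identity. For $w\in C_c^\infty(\Omega^{N-1})$ put $g=\sum_i\pi_i\cdot\nabla_{r_i}w\in\cW$. Then $\Pi Ag=\Delta_Uw$ and $\|Ag-\Pi Ag\|\le C\|\nabla^2w\|$. Lemma~\ref{lem:ell} gives $\|g\|_{\cV}+\|Ag\|\le C\|\Delta_Uw\|$. By \eqref{eq:anti},
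\[
|\ip{\Pi F}{\Delta_Uw}|=|\ip{AF}g+\ip{F-\Pi F}{Ag}|\le C(\|AF\|_*+|F|_1)\,\|\Delta_Uw\|.
\]
The density statement of Lemma~\ref{lem:ell} completes the proof.
\end{proof}

\subsection{The Response Equation}

Let $\Theta F(r,p)=F(r,-p)$. The words \emph{even} and \emph{odd} refer to $\Theta$, and $F^e,F^o$ are the even and odd parts of $F$. The operator $A$ reverses parity, whereas $Y_i$ and $\nabla_i^*\nabla_i$ preserve it. For $a,b\in\mathbb C$ define
\[
\cK_{a,b}F=AF+\gamma\sum_iY_i^*Y_iF+(\nabla_1^*\nabla_1+\nabla_N^*\nabla_N)(aF^e+bF^o).
\]
Thus $\cK_{\alpha,\alpha}=-L_0^*$. Let $\cW_0$ be the space of centred elements of $\cW$, and let $\cV_0^*$ be the space of functionals that vanish on constants.

\begin{proposition}\label{prop:inv}
If $\Re a,\Re b>0$, then $\cK_{a,b}\colon\cW_0\to\cV_0^*$ is an isomorphism. Its inverse is holomorphic in $(a,b)$.
\end{proposition}

\begin{proof}
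Write $\cK=\cK_{a,b}$ and let $F\in\cW_0$. By \eqref{eq:anti},
\[
|F|_1^2\le C\Re\ip{\cK F}{\bar F}\le C\|\cK F\|_*\|F\|_{\cV}.
\]
Moreover, $\|AF\|_*\le\|\cK F\|_*+C|F|_1$. Proposition~\ref{prop:hypo} now gives $\|F\|_{\cW}\le C\|\cK F\|_*$. So $\cK$ is injective with closed range.

If $g\in\cV$ annihilates the range, then $\cK\Theta g=0$ in the sense of distributions. Hence $\Theta g\in\cW$, and $g$ is constant by injectivity. The range is therefore $\cV_0^*$. Holomorphy follows because $\cK_{a,b}$ is a bounded operator that is affine in $(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ness}]
For a Gaussian partial derivative $\partial$ we have $\|\partial^*F\|^2=\|\partial F\|^2+\|F\|^2$. Hence $\Delta_{p_1}^*$ is bounded from $\cV$ to $\cV_0^*$. For small $|\delta|$, the series
\[
\rho_\delta=\sum_{m\ge0}\bigl(\alpha\delta\,\cK_{\alpha,\alpha}^{-1}\Delta_{p_1}^*\bigr)^m1
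\]
converges in $\cV$, has mean one, and solves $L_\delta^*\rho_\delta=0$. In the appendix we check that $\rho_\delta\mu_N$ is the unique invariant probability measure of \eqref{eq:sde}.
\end{proof}

\section{The Conductance and Thomson's Principle}\label{sec:thomson}

For $\Re a,\Re b>0$, let $h=\cK_{a,b}^{-1}(a\nabla_1^*p_1)$, with even part $f^\circ$ and odd part $u^\circ$. The equation for $h$ splits into
\begin{align}
Au^\circ+\gamma\sum_iY_i^*Y_if^\circ+a\nabla_1^*(\nabla_1f^\circ-p_1)+a\nabla_N^*\nabla_Nf^\circ&=0,\label{eq:even}\\
Af^\circ+\gamma\sum_iY_i^*Y_iu^\circ+b\nabla_1^*\nabla_1u^\circ+b\nabla_N^*\nabla_Nu^\circ&=0.\label{eq:odd}
\end{align}
Testing \eqref{eq:even} with $H$ shows that the two expressions in
\begin{equation}\label{eq:G}
G_N(a,b):=a\ip{p_1-\nabla_1f^\circ}{p_1}=a\ip{\nabla_Nf^\circ}{p_N}
\end{equation}
agree. Since $\Delta_{p_1}^*1=\nabla_1^*p_1$, for $a=b=\alpha$ we have $\rho_\delta=1+\delta h+O(\delta^2)$. Consequently,
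\begin{equation}\label{eq:response}
\cJ_N'(0)=G_N(\alpha,\alpha),\qquad T_{N,i}'(0)=d^{-1}\ip{f^\circ}{|p_i|^2}.
\end{equation}

\begin{lemma}\label{lem:G}
The function $G_N$ is holomorphic on $\{\Re a>0,\ \Re b>0\}$, and
\begin{align*}
\Re G_N=\gamma\sum_i\|Y_ih\|^2&+\Re a\,\bigl(\|\nabla_1f^\circ-p_1\|^2+\|\nabla_Nf^\circ\|^2\bigr)\\
&+\Re b\,\bigl(\|\nabla_1u^\circ\|^2+\|\nabla_Nu^\circ\|^2\bigr)\ge0.
\end{align*}
\end{lemma}

\begin{proof}
Holomorphy follows from Proposition~\ref{prop:inv}. Test the sum of \eqref{eq:even} and \eqref{eq:odd} with $\bar h$ and take real parts. The term containing $A$ vanishes by \eqref{eq:anti}, and
\[
a\ip{\nabla_1f^\circ-p_1}{\nabla_1\bar f^\circ}=a\|\nabla_1f^\circ-p_1\|^2-G_N.\qedhere
\]
\end{proof}

In the rest of this section $a,b>0$, and all functions are real.

\begin{definition}
A \emph{current with source} $s\in L^2$ is a tuple $c=(u,(\varphi_i)_{i<N},\varphi_-,\varphi_+)$ such that
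\begin{equation}\label{eq:current}
Au+\sum_iY_i^*\varphi_i+\nabla_1^*\varphi_-+\nabla_N^*\varphi_+=s.
\end{equation}
Here $u\in\cV$ is odd, the $\varphi_i$ are square-integrable matrix fields, and $\varphi_\pm$ are square-integrable vector fields. Its \emph{flux} is $\fj(c)=-\ip{\varphi_-}{p_1}$. Its \emph{dissipation} is
\[
\cE_{a,b}(c)=\sum_i\fe_i(u,\varphi)+b\bigl(\|\nabla_1u\|^2+\|\nabla_Nu\|^2\bigr)+\frac1a\bigl(\|\varphi_-\|^2+\|\varphi_+\|^2\bigr),
\]
where $\fe_i(u,\varphi)=\gamma\|Y_iu\|^2+\gamma^{-1}\|\varphi_i\|^2$. The associated bilinear form is $\cE_{a,b}(\cdot,\cdot)$.
\end{definition}

Equation \eqref{eq:current} implies $u\in\cW$. If $s=0$, testing it with $H_x$ gives
\begin{equation}\label{eq:flux}
\fj(c)=\ip u{j_x}+\ip{\varphi_x}{p_x\otimes p_{x+1}}\qquad\text{for all }1\le x<N.
\end{equation}
By \eqref{eq:even}, the tuple
\[
c_N^\circ=\bigl(u^\circ,\ (\gamma Y_if^\circ)_i,\ a(\nabla_1f^\circ-p_1),\ a\nabla_Nf^\circ\bigr)
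\]
is a current without source. By \eqref{eq:G} and Lemma~\ref{lem:G}, its flux and its dissipation both equal $G_N=G_N(a,b)$.

\begin{proposition}[Thomson's principle]\label{prop:thomson}
Every current $c$ with source $s$ satisfies
\begin{equation}\label{eq:pair}
\cE_{a,b}(c,c_N^\circ)=\fj(c)+\ip s{f^\circ}.
\end{equation}
Moreover, $G_N\ge\bigl(\frac{N-1}{\gamma d^2}+\frac2{ad}\bigr)^{-1}$. If $s=0$, then
\begin{equation}\label{eq:pyth}
\cE_{a,b}(c)=\frac{\fj(c)^2}{G_N}+\cE_{a,b}\Bigl(c-\frac{\fj(c)}{G_N}\,c_N^\circ\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Test \eqref{eq:current} with $f^\circ$, test \eqref{eq:odd} with $u$, and add. The terms containing $A$ cancel by \eqref{eq:anti}, which leaves \eqref{eq:pair}.

By \eqref{eq:adj}, the choice $u=0$, $\varphi_i=p_i\otimes p_{i+1}$, $\varphi_-=-d\,p_1$, $\varphi_+=d\,p_N$ is a current without source. It has flux $d^2$ and dissipation $(N-1)d^2/\gamma+2d^3/a$. The Cauchy--Schwarz inequality in \eqref{eq:pair} gives the lower bound on $G_N$. Expanding the last term of \eqref{eq:pyth} and using \eqref{eq:pair} proves \eqref{eq:pyth}.
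\end{proof}

\section{Restriction to Blocks}\label{sec:blocks}

\begin{standing}
From now on $d\ge3$ and functions are real. In Sections~\ref{sec:blocks}--\ref{sec:gk}, constants $C$ depend only on $d$, $\gamma$ and $\sigma$. The results of this section apply to both the chain and the ring.
\end{standing}

\subsection{Two Inequalities for the Noise}

The first inequality says that the noise damps odd functions at a rate independent of the number of particles.

\begin{lemma}\label{lem:gap}
Let $w\in L^2$ be odd and depend only on $r$ and on the momenta in a disjoint union of intervals, each containing at least two sites. Then $\|w\|^2\le C\sum_i\|Y_iw\|^2$, where the sum runs over the bonds lying inside one of these intervals.
\end{lemma}

\begin{proof}
Split the intervals into pieces $I$ of two or three sites. Let $\Theta_I$ reverse the momenta in $I$, and put $w_I=\frac12(w-\Theta_Iw)$. The $\Theta_I$ are commuting self-adjoint involutions whose product sends $w$ to $-w$. Diagonalizing them simultaneously gives $\|w\|^2\le\sum_I\|w_I\|^2$.

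The average of $w_I\circ O$ over the rotations $O\in SO(d|I|)$ of the momenta in $I$ is zero. The coordinate planes of the fields $Y_i^{lm}$ inside $I$ form a connected graph on the $d|I|$ coordinates. Hence every $O$ is a product of a bounded number of rotations in these planes. These fields commute with $\Theta_I$, so \eqref{eq:rot} gives $\|w_I\|^2\le C\sum_{i,i+1\in I}\|Y_iw\|^2$.
\end{proof}

The second inequality bounds the dissipation of a Langevin reservoir by that of the exchange with a neighbour that has been averaged out.

\begin{lemma}\label{lem:trace}
Let $p,q\in\R^d$ be independent standard Gaussian vectors, and let $Y^{lm}=q^m\partial_{p^l}-p^l\partial_{q^m}$. Suppose that $g(p,q)$ and $Yg$ are square-integrable, and let $g_0=\mathbb E_qg$. Then
\[
\|\nabla_pg_0\|\le C(\|Yg\|+\|g-g_0\|).
\]
\end{lemma}

\begin{proof}
The fields $Y^{lm}$ commute with the projections onto polynomials of bounded degree, so we may assume that $g$ is a polynomial. Fix $l$, write $y=p^l$, and regard the other components of $p$ as parameters. Put $\varrho=|q|$ and
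\[
Z=\sum_m\frac{q^m}\varrho\,Y^{lm}=\varrho\,\partial_y-y\,\partial_\varrho.
\]
Then $|Zg|\le|Yg|$. The field $Z$ annihilates the Gaussian density and has divergence $-(d-1)y/\varrho$. Also $Z(y/\varrho)=1+y^2/\varrho^2$. Integrating $(y/\varrho)Z(g^2)$ by parts gives
\[
(d-2)\,\|yg/\varrho\|^2=\|g\|^2+2\ip{yg/\varrho}{Zg}.
\]
Since $d\ge3$, all integrals are finite and there is no boundary term at $q=0$. We obtain the Hardy inequality $\|yg/\varrho\|\le\|g\|+2\|Zg\|$.

Next, average the identity $\partial_yg=\varrho^{-1}Zg+y\varrho^{-1}\partial_\varrho g$ over $q$, and integrate by parts in $\varrho$. This gives
\[
\partial_yg_0=\mathbb E_q\Bigl[\frac{Zg}\varrho\Bigr]+\mathbb E_q\Bigl[\Bigl(\varrho-\frac{d-2}\varrho\Bigr)\frac{yg}\varrho\Bigr].
\]
As $\mathbb E\varrho^{-2}<\infty$, it follows that $\|\partial_yg_0\|\le C(\|Yg\|+\|g\|)$. We apply this bound to $g-\bar g$, where $\bar g$ is the mean over $(y,q)$.

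It remains to estimate $g_0-\bar g$. Let $O$ be a quarter turn in the $(y,q^1)$-plane. Then $\mathbb E_q(g_0\circ O)=\bar g$, so
\[
g_0-\bar g=\mathbb E_q(g-g\circ O)+\mathbb E_q\bigl((g-g_0)\circ O\bigr).
\]
By \eqref{eq:rot}, $\|g_0-\bar g\|\le\frac\pi2\|Yg\|+\|g-g_0\|$. Integrating the squared estimates over the parameters and summing over $l$ proves the claim.
\end{proof}

\subsection{The Restricted Current}

A \emph{block} is an interval $\Lambda=\{x+1,\dots,x+n\}$, $n\ge2$, whose enlargement $\tL=\{x-1,\dots,x+n+2\}$ fits into the system. Let $M$ be the conditional expectation given the momenta in $\Lambda$ and the $n-1$ springs between them. Define $\tM$ in the same way for $\tL$. We write $\sum_\Lambda$ and $\sum_{\tL}$ for sums over the $n-1$ and $n+3$ bonds inside these intervals. The Gibbs measure is a product, so $M$ commutes with $Y_i$ for the bonds inside $\Lambda$, and likewise for $\tM$. We identify $\Lambda$ with a chain of length $n$.

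For $F\in\cV$ and square-integrable matrix fields $\Phi=(\Phi_i)$, define
\begin{gather*}
\Phi_-^\Lambda=M\bigl(\tau_xF-\Phi_x^\top p_x\bigr),\qquad\Phi_+^\Lambda=M\bigl(\Phi_{x+n}\,p_{x+n+1}-\tau_{x+n}F\bigr),\\
\fb(F,\Phi)=\|\nabla_{x+1}MF\|^2+\|\nabla_{x+n}MF\|^2+\|\Phi_-^\Lambda\|^2+\|\Phi_+^\Lambda\|^2.
\end{gather*}

\begin{lemma}\label{lem:restr}
We have
\begin{equation}\label{eq:bdry}
\fb(F,\Phi)\le C\bigl(\|\tM F-MF\|^2+\fe_x(F,\Phi)+\fe_{x+n}(F,\Phi)\bigr).
\end{equation}
Suppose further that $AF+\sum_iY_i^*\Phi_i=s\in L^2$. In the chain, terms $\nabla_1^*\Phi_-+\nabla_N^*\Phi_+$ with $\Phi_\pm\in L^2$ may be added on the left. Then $MF$ belongs to the space $\cW$ of the block, and in the block
\begin{equation}\label{eq:restr}
AMF+\sum_\Lambda Y_i^*M\Phi_i+\nabla_{x+1}^*\Phi_-^\Lambda+\nabla_{x+n}^*\Phi_+^\Lambda=Ms.
\end{equation}
\end{lemma}

\begin{proof}
Let $w=\tM F-MF$. The tension $\tau_x$ is centred, independent of the block, and measurable with respect to $\tL$. So $M(\tau_xF)=M(\tau_xw)$, and
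\[
\|\Phi_-^\Lambda\|\le\sigma\|w\|+\sqrt d\,\|\Phi_x\|.
\]
The same bound holds for $\Phi_+^\Lambda$, with $\Phi_{x+n}$ in place of $\Phi_x$. Let $g$ be the conditional expectation of $F$ given the block and $p_{x+n+1}$. Then $\|Y_{x+n}g\|\le\|Y_{x+n}F\|$ and $\|g-MF\|\le\|w\|$. Lemma~\ref{lem:trace}, applied with $(p,q)=(p_{x+n},p_{x+n+1})$, bounds $\nabla_{x+n}MF$. The left end is symmetric, and \eqref{eq:bdry} follows.

Now let $g$ be a smooth compactly supported function of the block. By (V3) it belongs to the space $\cW$ of the whole system, so we may test the given equation with it. If $A_\Lambda$ denotes the Hamiltonian vector field of the block, then
\begin{gather*}
Ag=A_\Lambda g-\tau_x\cdot\nabla_{x+1}g+\tau_{x+n}\cdot\nabla_{x+n}g,\\
Y_xg=-p_x\otimes\nabla_{x+1}g,\qquad Y_{x+n}g=\nabla_{x+n}g\otimes p_{x+n+1}.
\end{gather*}
The reservoirs and the other bonds outside $\Lambda$ do not act on $g$. This gives \eqref{eq:restr} in the sense of distributions. Together with \eqref{eq:bdry}, it shows that $MF\in\cW$.
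\end{proof}

For odd $u$ we write $c^\Lambda=(Mu,(M\varphi_i),\varphi_-^\Lambda,\varphi_+^\Lambda)$. If $(u,\varphi)$ satisfies the hypothesis of Lemma~\ref{lem:restr}, this is a current on the block with source $Ms$. Its flux is
\begin{equation}\label{eq:rflux}
\fj(c^\Lambda)=-\ip{\varphi_-^\Lambda}{p_{x+1}}=\ip u{j_x}+\ip{\varphi_x}{p_x\otimes p_{x+1}}.
\end{equation}
It is essential that the next estimate holds with the constant one.

\begin{proposition}\label{prop:contract}
There is $C_*=C_*(d,\gamma,\sigma)$ with the following property. If $a\ge C_*$ and $0<b\le1/C_*$, then for every block, every odd $u\in\cV$ and all square-integrable $\varphi$,
\[
\cE_{a,b}(c^\Lambda)\le\sum_{\tL}\fe_i(u,\varphi).
\]
\end{proposition}

\begin{proof}
The dissipation lost by conditioning is
\[
\mathfrak d=\sum_{\tL}\fe_i(u,\varphi)-\sum_\Lambda\fe_i(Mu,M\varphi).
\]
By Jensen's inequality, each bond contributes a nonnegative amount to $\mathfrak d$. In particular, $\fe_x(u,\varphi)+\fe_{x+n}(u,\varphi)\le\mathfrak d$.

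The function $w=\tM u-Mu$ is odd. For a bond inside $\Lambda$ we have $Y_iw=(\tM-M)Y_iu$, so
\[
\|Y_iw\|^2\le\|Y_iu\|^2-\|Y_iMu\|^2.
\]
For $i\in\{x-1,x+n+1\}$ we have $Y_iMu=0$, so $\|Y_iw\|\le\|Y_iu\|$. Apply Lemma~\ref{lem:gap} with the three intervals $\{x-1,x\}$, $\Lambda$ and $\{x+n+1,x+n+2\}$. It gives $\|w\|^2\le C\mathfrak d$. By \eqref{eq:bdry}, there is $C_*$ with $\fb(u,\varphi)\le C_*\mathfrak d$. Hence
\[
\cE_{a,b}(c^\Lambda)\le\sum_\Lambda\fe_i(Mu,M\varphi)+\max(b,1/a)\,C_*\mathfrak d\le\sum_{\tL}\fe_i(u,\varphi).\qedhere
\]
\end{proof}

We call a pair $(a,b)$ as in this proposition \emph{contracting}.

\section{Proof of Fourier's Law}\label{sec:fourier}

\subsection{Convergence of the Conductivity}

Fix $n\ge2$, a contracting pair $(a,b)$, and arbitrary $a',b'>0$. Abbreviate $G_n=G_n(a,b)$ and $G_N'=G_N(a',b')$, and let $c_n^\circ$ and $c_N^\circ$ be the corresponding currents. For $N\ge n+4$ put $K=\lfloor(N-1)/(n+3)\rfloor$. Consider the blocks $\Lambda_1,\dots,\Lambda_K$ with enlargements
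\[
\tL_m=\{(m-1)(n+3)+1,\dots,m(n+3)+1\}.
\]
No two enlargements share a bond. Let $c^m$ be the restriction of $c_N^\circ$ to $\Lambda_m$. By Lemma~\ref{lem:restr}, \eqref{eq:flux} and \eqref{eq:rflux}, it has no source and its flux is $G_N'$. Set
\[
\epsilon_m=\cE_{a,b}\bigl(c^m-(G_N'/G_n)\,c_n^\circ\bigr)\ge0.
\]
Identity \eqref{eq:pyth} and Proposition~\ref{prop:contract} give the superadditivity inequality
\begin{equation}\label{eq:super}
K\,\frac{(G_N')^2}{G_n}+\sum_{m=1}^K\epsilon_m=\sum_{m=1}^K\cE_{a,b}(c^m)\le\cE_{a',b'}(c_N^\circ)=G_N'.
\end{equation}

\begin{theorem}\label{thm:conv}
Let $\kappa$ be the infimum of $(n+3)G_n(a,b)$ over all $n\ge2$ and all contracting pairs. Then $\gamma d^2\le\kappa<\infty$. Moreover, $NG_N(a,b)\to\kappa$ for every contracting pair, and $NG_N(\alpha,\alpha)\to\kappa$ for every $\alpha>0$.
\end{theorem}

\begin{proof}
By \eqref{eq:super} we have $KG_N'\le G_n$. Hence $\limsup_NNG_N(a',b')\le\kappa$ for all $a',b'>0$. For a contracting pair, the definition of $\kappa$ also gives $(N+3)G_N(a,b)\ge\kappa$. So $NG_N(a,b)\to\kappa$ for such pairs, and Proposition~\ref{prop:thomson} yields $\kappa\ge\gamma d^2$.

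Now fix $\alpha>0$ and consider
\[
g_N(z)=\frac1{1+NG_N(\alpha z,\alpha/z)},\qquad\Re z>0.
\]
By Lemma~\ref{lem:G}, these functions are holomorphic and bounded by one. For all sufficiently large real $z$, the pair $(\alpha z,\alpha/z)$ is contracting, so $g_N(z)\to(1+\kappa)^{-1}$. By Vitali's theorem and the identity theorem, $g_N$ converges to this constant on the whole half-plane. Taking $z=1$ completes the proof.
\end{proof}

\subsection{The Temperature Profile}

\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
The first assertion follows from \eqref{eq:response} and Theorem~\ref{thm:conv}. For the second, take $a'=b'=\alpha$ above and write $\theta_i=T_{N,i}'(0)$. By \eqref{eq:G} and \eqref{eq:adj},
\begin{equation}\label{eq:ends}
1-\theta_1=\theta_N=\frac{G_N'}{\alpha d}\longrightarrow0.
\end{equation}
For a current $c$ and a set $I$ of bonds, let
\[
D_I(c)=\frac1{\gamma d^2}\sum_{i\in I}\ip{\varphi_i}{p_i\otimes p_{i+1}}.
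\]
By the Cauchy--Schwarz inequality, $|D_I(c)|^2\le C|I|\,\cE(c)$ for any choice of the boundary couplings in $\cE$. By \eqref{eq:adj}, $D_{\{i\}}(c_N^\circ)=\theta_i-\theta_{i+1}$.

If $I$ is the set of bonds of $\Lambda_m$, then $D_I(c_N^\circ)=D_I(c^m)$. This number differs by at most $C\sqrt{n\epsilon_m}$ from
\[
D=(G_N'/G_n)\,D_{\{1,\dots,n-1\}}(c_n^\circ),
\]
which does not depend on $m$. Let $K_i=\lfloor(i-1)/(n+3)\rfloor$. The bonds $1,\dots,i-1$ consist of the bonds of $\Lambda_1,\dots,\Lambda_{K_i}$ and at most $4K+n+3$ others. Therefore
\[
|\theta_1-\theta_i-K_iD|\le C\Bigl(N\sum_m\epsilon_m\Bigr)^{1/2}+C\bigl((4K+n+3)\,G_N'\bigr)^{1/2}=:\eta_{N,n}.
\]
Using this also for $i=N$, we eliminate $D$ and obtain
\begin{equation}\label{eq:profile}
\Bigl|\theta_1-\theta_i-\frac{K_i}K(\theta_1-\theta_N)\Bigr|\le2\eta_{N,n}.
\end{equation}
By \eqref{eq:super} and Theorem~\ref{thm:conv},
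\[
\limsup_{N\to\infty}\eta_{N,n}\le C\Bigl(\kappa-\frac{\kappa^2}{(n+3)G_n}\Bigr)^{1/2}+C\Bigl(\frac{4\kappa}{n+3}\Bigr)^{1/2}.
\]
The right-hand side tends to zero as $n\to\infty$. For fixed $n$ we have $\max_i|K_i/K-i/N|\to0$. The assertion now follows from \eqref{eq:ends} and \eqref{eq:profile}.
\end{proof}

\section{Identification with the Green--Kubo Conductivity}\label{sec:gk}

\subsection{The Resolvent Equation on the Ring}

The stochastic flow of the ring is smooth and preserves both $H$ and Lebesgue measure. The sublevel sets of $H$ are compact. Hence the flow is global, the Gibbs measure is invariant, and the semigroup maps $\cD$ into itself. So $\cD$ is a core for the generator $L$ in $L^2$, and it follows that the domain of $L$ is contained in $\cW$.

Fix $\lambda\in(0,1]$ and write $\kappa'=\kappa_N(\lambda)$. Let $\xi=-\Theta(\lambda-L)^{-1}J$, with even part $f$ and odd part $u$. These functions are centred and translation invariant. Since $J$ is odd, we have $\lambda\xi+A\xi+\gamma\sum_iY_i^*Y_i\xi=J$, and
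\begin{equation}\label{eq:ringenergy}
\lambda\|\xi\|^2+\gamma\sum_i\|Y_i\xi\|^2=\ip J\xi=\ip Ju=N(\kappa'-\gamma d^2).
\end{equation}
Moreover, $\sum_iY_i^*Y_iJ=2dJ$ and $\|J\|^2=N\sigma^2$. The Cauchy--Schwarz inequality gives $\ip J\xi^2\le\frac{N\sigma^2}{2d}\sum_i\|Y_i\xi\|^2$. With \eqref{eq:ringenergy}, this yields
\begin{equation}\label{eq:bounds}
\gamma d^2\le\kappa'\le\gamma d^2+\frac{\sigma^2}{2d\gamma},\qquad\|f\|^2\le\frac{CN}\lambda.
\end{equation}

Put $\varphi_i=\gamma(Y_if+p_i\otimes p_{i+1})$ and $\psi_i=\gamma Y_iu$. By \eqref{eq:adj}, the sum $\sum_iY_i^*(p_i\otimes p_{i+1})$ vanishes on the ring. The equation for $\xi$ therefore splits into
\begin{equation}\label{eq:ringsplit}
Au+\sum_iY_i^*\varphi_i=-\lambda f,\qquad Af+\sum_iY_i^*\psi_i=J-\lambda u.
\end{equation}
Translation invariance and \eqref{eq:adj} give $\ip{Y_if}{p_i\otimes p_{i+1}}=0$. So \eqref{eq:ringenergy} implies, for each bond,
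\begin{equation}\label{eq:perbond}
\ip u{j_i}+\ip{\varphi_i}{p_i\otimes p_{i+1}}=\kappa',\qquad\fe_i(u,\varphi)\le\kappa',\qquad\fe_i(f,\psi)\le\kappa'.
\end{equation}
Finally, let $v(n)=\|Mf\|^2$ for an interval of $n$ sites. Disjoint intervals are independent and $f$ is centred, so Bessel's inequality gives
\begin{equation}\label{eq:v}
v(n)\le\frac{\|f\|^2}{\lfloor N/n\rfloor}\le\frac{Cn}\lambda\qquad\text{for }n\le N.
\end{equation}

\subsection{Comparison with the Open Chain}

\begin{proof}[Proof of Theorem~\ref{thm:gk}]
\emph{Upper bound.} Fix $n$ and a contracting pair $(a,b)$, and let $f^\circ$ and $c_n^\circ$ refer to the chain of length $n$ with these couplings. Restrict $(u,\varphi)$ to a block of $n$ sites. By \eqref{eq:ringsplit}, \eqref{eq:perbond} and Section~\ref{sec:blocks}, the result has source $-\lambda Mf$, flux $\kappa'$, and dissipation at most $(n+3)\kappa'$. From \eqref{eq:pair} and \eqref{eq:v} we obtain
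\[
\kappa'\le\bigl((n+3)\,\kappa'\,G_n(a,b)\bigr)^{1/2}+C\sqrt{n\lambda}\,\|f^\circ\|.
\]
The norm $\|f^\circ\|$ depends on neither $N$ nor $\lambda$. Let $N\to\infty$, then $\lambda\downarrow0$, and finally take the infimum over $n,a,b$. This gives
\[
\limsup_{\lambda\downarrow0}\ \limsup_{N\to\infty}\ \kappa_N(\lambda)\le\kappa.
\]

\emph{Lower bound.} Let $m\ge1$ and $N>8m$. The sum of $v(n+4)-v(n)$ over $n=4m,4m+4,\dots,8m-4$ is at most $v(8m)$. By \eqref{eq:v}, one of these $n$ satisfies
\[
\|\tM f-Mf\|^2=v(n+4)-v(n)\le C/\lambda
\]
for the block $\Lambda=\{1,\dots,n\}$. By \eqref{eq:bdry} and \eqref{eq:perbond}, $\fb(f,\psi)\le C/\lambda$.

On the block, define $F=Mf+\sum_{x<n}H_x$. We have $MJ=\sum_{x<n}j_x$. Thus \eqref{eq:Hx}, \eqref{eq:restr} and the second equation in \eqref{eq:ringsplit} give
\begin{equation}\label{eq:F}
AF+\sum_\Lambda Y_i^*M\psi_i+\nabla_1^*\psi_-^\Lambda+\nabla_n^*\psi_+^\Lambda=-\lambda Mu.
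\end{equation}
Moreover,
\[
\gamma Y_iF=M\varphi_i,\qquad\nabla_1F=\nabla_1Mf+(n-1)p_1,\qquad\nabla_nF=\nabla_nMf.
\]
Now let $c_n^\circ=(u^\circ,(\varphi_i^\circ),\varphi_-^\circ,\varphi_+^\circ)$ and $G_n$ refer to the couplings $a=b=1$. Test \eqref{eq:F} with $u^\circ$, test equation \eqref{eq:current} for $c_n^\circ$ with $F$, and add. Since $\ip{\varphi_-^\circ}{p_1}=-G_n$, we find
\begin{align*}
(n-1)G_n={}&\sum_\Lambda\bigl(\gamma\ip{MY_iu}{Y_iu^\circ}+\gamma^{-1}\ip{M\varphi_i}{\varphi_i^\circ}\bigr)+\lambda\ip{Mu}{u^\circ}\\
&+\ip{\psi_-^\Lambda}{\nabla_1u^\circ}+\ip{\psi_+^\Lambda}{\nabla_nu^\circ}+\ip{\nabla_1Mf}{\varphi_-^\circ}+\ip{\nabla_nMf}{\varphi_+^\circ}.
\end{align*}
Lemma~\ref{lem:gap} gives $\|Mu\|^2\le Cn$ and $\|u^\circ\|^2\le CG_n$. We apply the Cauchy--Schwarz inequality to all the remaining terms together, and use $\cE_{1,1}(c_n^\circ)=G_n$. The result is
\[
(n-1)G_n\le\sqrt{G_n}\,\bigl((n-1)\kappa'+C/\lambda\bigr)^{1/2}+C\lambda\sqrt{nG_n}.
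\]
Since $n\ge4m$, it follows that
\[
\inf_{n\ge4m}\sqrt{(n-1)G_n(1,1)}\le\Bigl(\kappa_N(\lambda)+\frac C{\lambda m}\Bigr)^{1/2}+C\lambda.
\]
Let $N\to\infty$ and then $m\to\infty$. By Theorem~\ref{thm:conv},
\[
\sqrt\kappa\le\liminf_{N\to\infty}\sqrt{\kappa_N(\lambda)}+C\lambda.
\]
Together with the upper bound, this proves the convergence. The bounds on $\kappa$ follow from \eqref{eq:bounds}.
\end{proof}

\appendix
\section{Deferred Proofs from Section~\ref{sec:hypo}}\label{app}

Fix a smooth function $\chi\colon\R\to[0,1]$ that equals one on $(-\infty,1]$ and vanishes on $[2,\infty)$. For $R\ge1$ let $\chi_R=\chi(H/R)\in\cD$. Then $A\chi_R=0$ and $Y_i\chi_R=0$. Since $|p_i|^2\le2H$, we have $|\nabla_i\chi_R|\le CR^{-1/2}$. The functions $p_i\cdot\nabla_i\chi_R$ and $\Delta_{p_i}\chi_R$ are uniformly bounded and tend to zero pointwise as $R\to\infty$.

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
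i) The gradient of $V\chi(V/R)$ is bounded by $C|\nabla V|$. By (V2) and (V3), the variances of these functions are bounded. Writing the variance as a double integral and using Fatou's lemma, we get $V\in L^2(\nu)$. Moreover,
\[
\int\chi(V/R)\nabla V\dd\nu=\int\nabla\bigl(\chi(V/R)\bigr)\dd\nu\longrightarrow0.
\]

ii) Let $X_1,X_2,\dots$ be the vector fields appearing in $|\cdot|_1$, and let $F\in\cV$. Then $\chi_RF\to F$ in $\cV$. If $F\in\cW$, the Hahn--Banach theorem gives $AF=g_0+\sum_jX_j^*g_j$ with all $g_j\in L^2$. Hence
\[
A(\chi_RF)=\chi_Rg_0+\sum_j\bigl(X_j^*(\chi_Rg_j)+(X_j\chi_R)\,g_j\bigr),
\]
which converges to $AF$ in $\|\cdot\|_*$. We may thus assume that $F$ and the $g_j$ have compact support.

Let $S_\varepsilon$ be a standard mollifier. Friedrichs' lemma states that $XS_\varepsilon g-S_\varepsilon Xg\to0$ in $L^2$ whenever $g\in L^2$ has compact support and $X$ is a first-order operator with smooth coefficients. It gives $S_\varepsilon F\to F$ in $\cV$, and
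\[
AS_\varepsilon F-S_\varepsilon g_0-\sum_jX_j^*S_\varepsilon g_j\longrightarrow0\qquad\text{in }L^2.
\]
Therefore $AS_\varepsilon F\to AF$ in $\|\cdot\|_*$. Identity \eqref{eq:anti} extends from $\cD$ by continuity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ell} -- Density]
We show that $\Delta_U$ is essentially self-adjoint on $C_c^\infty(\Omega^{N-1})$. The Poincar\'e inequality then implies that the range of its closure consists of all centred functions.

Let $w\in L^2$ be a real distributional solution of $\Delta_Uw=w$. It is smooth, and we must show that it vanishes. For compactly supported Lipschitz $\eta$, integration by parts gives
\[
\mathcal Q:=\|\nabla(\eta w)\|^2+\|\eta w\|^2=\|w\nabla\eta\|^2.
\]
Let $\omega=(1+|\nabla U|^2)^{1/2}$. By \eqref{eq:weight}, $\|\omega\eta w\|^2\le C_0\mathcal Q$ for some $C_0$. Choose $\varepsilon$ with $8\varepsilon^2C_0\le\frac12$. By (V4), there is $t\ge1$ such that $|\nabla\omega|\le2\varepsilon\omega^2$ on $\{\omega\ge t\}$. For $\eta=\chi(U/R)\min(1,t/\omega)$ we then have
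\[
|\nabla\eta|\le Ct/R+2\varepsilon\omega\eta.
\]
Hence $\mathcal Q\le2(Ct/R)^2\|w\|^2+\frac12\mathcal Q$. Letting $R\to\infty$ gives $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ness} -- Identification of the Invariant Measure]
The function $H$ has compact sublevel sets and $L_\delta H$ is bounded above. So the solution of \eqref{eq:sde} never leaves $E_N$.

We first prove uniqueness. Since $[\partial_{p_i^l},Y_i^{lm}]=-\partial_{p_{i+1}^m}$, the noise fields generate all momentum directions. Brackets of these with the drift give all directions in $r$. Thus the parabolic H\"ormander condition holds \cite{Ho}, and the semigroup is strong Feller. By Chow's theorem, the controlled noise fields can move the momenta between any two values in arbitrarily short time. The differences $Q(p_{i+1}-p_i)$ can be prescribed freely, so $r$ can be steered approximately along any polygonal path in the connected set $\Omega^{N-1}$. By the support theorem \cite{SV}, the process is irreducible. An irreducible strong Feller semigroup has at most one invariant probability measure \cite[Chapter~4]{DZ}.

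Next, let $g\in\cD$ and $\lambda>0$, and let $w$ be the $\lambda$-resolvent of the process applied to $g$. It is bounded, it solves $(\lambda-L_\delta)w=g$, and it is smooth by hypoellipticity. Since $\chi_Rw\in\cD$,
\[
0=\ip{\rho_\delta}{L_\delta(\chi_Rw)}=\ip{\rho_\delta}{\chi_R(\lambda w-g)+wL_\delta\chi_R}+2\alpha\sum_{i\in\{1,N\}}T_i\ip w{\nabla_i^*(\rho_\delta\nabla_i\chi_R)}.
\]
Let $R\to\infty$, using $\rho_\delta\in\cV$ and the bounds on $\chi_R$. We obtain $\lambda\ip{\rho_\delta}w=\ip{\rho_\delta}g$. As $\lambda$ and $g$ are arbitrary, the signed measure $\rho_\delta\mu_N$ is invariant. Its positive and negative parts are then invariant as well. They are mutually singular and the total mass is one, so uniqueness forces the negative part to vanish.
\end{proof}

\end{document}
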